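\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{df}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title{A blow-up theorem for supercritical equations of KdV type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Index theory can often decide whether a traveling wave of $u_t+u_{xxx}+(f(u))_x=0$ is stable \cite{BSS,BJK}, but it does not say how severe the dynamics outside the stable regime can be. When $f$ is focusing and grows faster than $u^5$, computations have long indicated that solutions form self-similar singularities \cite{BDKM}. To our knowledge this has been proved only for powers slightly larger than five \cite{Koch,Lan}, and for no supercritical polynomial.

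We prove that smooth solutions blow up in finite time, on the line and on every torus, for every focusing polynomial $f$ of degree at least six. This decides global regularity for all polynomials of degree other than five. Blow-up data are dense in $L^2$ and accumulate at every periodic traveling wave, whatever its stability index. We also obtain blow-up in $H^2(\R)$ for every real power $p>5$.

The main step is to construct a self-similar profile for each $p>5$. The profile equation is the traveling wave equation with drifting constants of integration, and we solve it by shooting and counting oscillations.
\end{abstract}

\section{Introduction and Preliminaries}

Behind every stability question for a nonlinear wave lies a more basic one: whether smooth solutions stay smooth. We study this question for the equations of KdV type
\begin{equation}\label{gkdv}
u_t+u_{xxx}+(f(u))_x=0 .
\end{equation}
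If $F'=f$, the traveling waves of speed $c$ satisfy
\begin{equation}\label{tw}
u_{xx}=a+cu-f(u),\qquad \tfrac12u_x^2=E+au+\tfrac c2u^2-F(u)
\end{equation}
with constants $a$ and $E$. Bronski, Johnson and Kapitula \cite{BJK} counted the potentially unstable eigenvalues of a periodic wave using the geometry of the parameter space $(a,E,c)$. Their examples end at the $L^2$ critical power $f=u^5$. Our goal is to show that beyond this power the flow breaks down, and the same parameter space organizes the proof.

For real $p>5$ let $f_0(u)$ be either $|u|^p$ (the \emph{even case}) or $|u|^{p-1}u$ (the \emph{odd case}). Let $F_0$ be its antiderivative vanishing at zero. Put
\[
\alpha=\frac2{p-1}\in\Big(0,\frac12\Big),\qquad \lambda=(-3t)^{1/3},\qquad z=-\frac x\lambda\qquad(t<0).
\]
Then $u_0(x,t)=\lambda^{-\alpha}V(z)$ solves \eqref{gkdv} with $f=f_0$ exactly when
\begin{equation}\label{P}
V'''=(z-q)V'+\alpha V,\qquad q:=f_0'(V).
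\end{equation}
Given a solution of \eqref{P}, define functions $a(z)$ and $E(z)$ by imposing \eqref{tw} with $c=z$:
\begin{equation}\label{aE}
V''=a+zV-f_0(V),\qquad \tfrac12V'^2=E+aV+\tfrac z2V^2-F_0(V).
\end{equation}
Differentiation gives
\begin{equation}\label{drift}
a'=-(1-\alpha)V,\qquad E'=\big(\tfrac12-\alpha\big)V^2 .
\end{equation}
Thus a self-similar solution traces a path in the parameter space of traveling waves. The inequality $p>5$ says precisely that $E$ increases along this path.

\begin{notation}
The domain $\X$ is either $\R$ or a torus of any length, and $H^\infty=\bigcap_sH^s(\X)$. We write $s_c=\frac12-\alpha$ for the scaling-critical Sobolev exponent. A smooth function is flat at a point if it vanishes there with all its derivatives. It is rapidly decreasing at $+\infty$ or $-\infty$ if it decays there, with all its derivatives, faster than every power.
\end{notation}

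\begin{df}
A real polynomial is focusing if its degree is even or its leading coefficient is positive.
\end{df}

If $f$ is focusing of degree $p\ge2$, we can multiply $u$ by a real constant to make the leading term $u^p$. We always do so. The following is our main result.

\begin{thm}\label{main}
Let $f$ be a focusing polynomial of degree $p\ge6$. Let $\bar u$ be a smooth solution of \eqref{gkdv} on $\X\times[-t_1,0]$ that is bounded with all its derivatives, for instance zero or a periodic traveling wave. Let $0\le s<s_c$ and $\epsilon>0$. Then there are $t_0>0$ and a smooth solution $u$ of \eqref{gkdv} on $\X\times[-t_0,0)$ such that
\[
u-\bar u\in C([-t_0,0);H^\infty),\qquad \sup_{-t_0\le t<0}\|u(t)-\bar u(t)\|_{H^s}<\epsilon,
\]
and $u$ blows up at $t=0$. More precisely, there is a nonzero solution $V$ of \eqref{P}, depending only on $p$, such that as $t\uparrow0$
\[
\lambda^\alpha u(-\lambda z,t)\to V(z)\ \text{locally uniformly},\qquad
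\lambda^{\alpha+\frac12}\|u_x-\bar u_x\|_{L^2}\to\|V'\|_{L^2(\R)}\in(0,\infty).
\]
\end{thm}

Any element of $H^\infty$ can serve as $\bar u(0)$. Hence smooth data that blow up are dense in $H^s(\X)$ for $0\le s<s_c$. The theorem also gives the converse to the classical global existence theory.

\begin{cor}\label{class}
Let $f$ be a real polynomial of degree $p\ne5$. Every solution of \eqref{gkdv} with data in $H^\infty(\X)$ is global if and only if $p\le4$ or $f$ is not focusing.
\end{cor}

Non-integer powers are treated in Theorem \ref{real}.

\section{Background and Main Results}

Bona, Souganidis and Strauss \cite{BSS} proved that the solitary waves for $f=u^p$ are unstable when $p>5$. Bona, Dougalis, Karakashian and McKinney \cite{BDKM} followed this instability numerically on a periodic domain and observed self-similar blow-up. Bona and Weissler \cite{BW} constructed similarity solutions, which however lie outside the energy space.

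At the critical power $p=5$, blow-up on the line was proved by Martel and Merle \cite{MM}. For $p$ slightly larger than $5$, Koch \cite{Koch} obtained profiles of finite energy by bifurcation from the solitary wave. In the same range Lan \cite{Lan} found an open set of $H^1$ data that blow up. These are the closest results known to us, and all of them are perturbations of the critical solitary wave. The theory of periodic waves has meanwhile concentrated on their immediate neighborhood: see \cite{BJK,BMR} for periodic perturbations and \cite{BdR} for localized ones.

The argument below has no small parameter in the equation. It belongs to the classical method of topological shooting with oscillation counts, and it yields the following.

\begin{thm}\label{profile}
For every real $p>5$, in both the even and the odd case, \eqref{P} has a nonzero solution on $\R$ such that
\begin{equation}\label{symbol}
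|V^{(k)}(z)|\le C_k(1+|z|)^{-\alpha-k}
\end{equation}
for $0\le k\le5$. If $f_0$ is a polynomial, \eqref{symbol} holds for every $k$.
\end{thm}

The plan is as follows. The solutions that do not oscillate at $-\infty$ form a family $V_\kappa\sim\kappa|z|^{-\alpha}$. For large $\kappa$ they are trapped near the center of the phase portrait of \eqref{tw}. For small $\kappa$ the growth of $E$ carries them over the saddle. We show that some intermediate $V_\kappa$ must decay at $+\infty$.

We begin with the behavior of solutions at the two ends.

\begin{lem}\label{ends}
Let $\nu\in\mathbb C$, and let $\tilde q=O(z^{-2})$ be smooth with derivatives of polynomial growth. Consider
\[
W'''+((\tilde q-z)W)'+\nu W=H .
\]
If $H$ is rapidly decreasing at $-\infty$, exactly one solution is rapidly decreasing there. If $H$ is rapidly decreasing at $+\infty$, the solutions that are rapidly decreasing there form an affine line. If $\nu$ and $H$ depend holomorphically on a parameter, then locally so do this solution and a parametrization of this line.
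\end{lem}

\begin{proof}
Write $z=\pm r$ with $r\ge1$, and put
\[
A=W''+(\tilde q-z)W,\quad X_1=-A/z,\quad X_2=W-X_1,\quad X_3=r^{-1/2}\partial_rW .
\]
Then
\begin{align*}
\partial_rX_1&=(\nu W-X_1-H)/r,\qquad \partial_rX_2=r^{1/2}X_3-\partial_rX_1,\\
\partial_rX_3&=\pm r^{1/2}X_2-X_3/(2r)-r^{-1/2}\tilde qW .
\end{align*}
This has the form $\partial_rX=r^{1/2}J_\pm X+r^{-1}(B(r)X+h)$, with $B$ bounded and $h$ rapidly decreasing. The matrix $J_-$ is skew, and $J_+$ is symmetric with eigenvalues $0,1,-1$.

Use Duhamel's formula for $r^{1/2}J_\pm$ on $[r_0,\infty)$. Integrate every component from infinity, except the one belonging to the eigenvalue $-1$ of $J_+$. Integrate that one from $r_0$, with an arbitrary initial value. In the norm $\sup r^N|X|$ the integral operator, including the factor $r^{-1}$, has norm at most $C/N$ once $r_0^{3/2}\ge2N$. So for large $N$ we have a contraction.

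Hence the solutions with $X=O(r^{-N})$ form a point in the first case and a line in the second. These sets decrease with $N$, so they do not depend on $N$. The equation then gives the decay of all derivatives. Holomorphy follows from the Neumann series.
\end{proof}

\begin{lem}\label{family}
For each $\kappa>0$ there is a solution $V_\kappa$ of \eqref{P} near $-\infty$ with a termwise differentiable expansion
\[
V_\kappa\sim\kappa|z|^{-\alpha}\big(1+c_1|z|^{-3}+c_2|z|^{-6}+\cdots\big).
\]
The Cauchy data of $V_\kappa/\kappa$ are continuous in $\kappa$. As $\kappa\to0$ they converge to those of
\[
\Psi_0(z)=\frac1{\Gamma(\alpha)}\int_0^\infty s^{\alpha-1}e^{sz-s^3/3}\,ds .
\]
\end{lem}

\begin{proof}
For positive $\Psi=V/\kappa$ the equation reads
\[
\Psi'''+\kappa^{p-1}(\Psi^p)'=z\Psi'+\alpha\Psi ,
\]
which also makes sense at $\kappa=0$. The left side lowers the order of the series by three. The right side multiplies $|z|^{-\alpha-3j}$ by $-3j$. So the $c_j$ are determined recursively and are continuous in $\kappa\ge0$.

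Subtract a long partial sum. The remainder solves the first order system in the proof of Lemma \ref{ends}, with $\nu=1-\alpha$, with forcing of arbitrarily high order, and with a nonlinear term of Lipschitz constant $O(r^{-5/2})$. The same contraction gives a unique remainder of size $O(r^{-N})$, locally uniformly and continuously in $\kappa\ge0$. By uniqueness the solution is independent of the truncation.

Finally $\Psi_0$ solves the equation for $\kappa=0$, as one sees by integrating $\partial_s(s^\alpha e^{sz-s^3/3})$. It has the required expansion by Watson's lemma.
\end{proof}

We continue each $V_\kappa$ to the right as far as it exists. By uniqueness for \eqref{P} its zeros are isolated, so $E$ is strictly increasing. At a zero of $V$ we have $E=\frac12V'^2$. Hence there are no zeros where $E<0$, and all zeros are simple where $E>0$.

\begin{df}
A number $\kappa>0$ is admissible if $V_\kappa$ exists on $\R$ and $|V_\kappa|^{p-1}=o(z)$ as $z\to+\infty$.
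\end{df}

The next lemma reduces Theorem \ref{profile} to finding one admissible $\kappa$.

\begin{lem}\label{decay}
Let $\kappa$ be admissible and $V=V_\kappa$. Then $z^\alpha V$ has a finite limit $\kappa_+$ at $+\infty$, and \eqref{symbol} holds for $k\le5$. It holds for all $k$ if $f_0$ is a polynomial or $\kappa_+\ne0$. If $\kappa_+=0$, then $V,\dots,V^{(5)}$ decay at $+\infty$ faster than every power.
\end{lem}

\begin{proof}
We claim that $V=O(z^\gamma)$ with $\gamma\le\alpha/2$ implies $V^{(k)}=O(z^{\gamma-k})$ for $k\le5$. Suppose this holds up to some $k\le4$. Then $(z-q)^{(j)}=O(z^{1-j})$ for $1\le j\le k$. Differentiating \eqref{P} $k$ times, we find that $W=V^{(k+1)}$ satisfies
\[
-W''+(z-q)W=O(z^{\gamma-k}),
\]
with $z-q\ge z/2$ for large $z$. By the mean value theorem $W=O(z)$ along a sequence tending to infinity. The maximum principle gives $|W|\le Cz^{\gamma-k-1}+\delta z^2$ for all $\delta>0$, with $C$ independent of $\delta$. This proves the claim.

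With $\gamma=\alpha/2$ we get $V'+\alpha V/(z-q)=O(z^{\alpha/2-4})$, so $V$ is bounded. Now use
\[
(z^\alpha V)'=z^{\alpha-1}(V'''+qV').
\]
With $\gamma=0$ the right side is $O(z^{\alpha-2})$. So $\kappa_+$ exists and we may take $\gamma=-\alpha$. If $\kappa_+=0$, the same identity improves any $\gamma\le-\alpha$ to $\gamma-3$. The induction on $k$ was limited only by the smoothness of $f_0$ at zero. That limit disappears if $f_0$ is a polynomial or $\kappa_+\ne0$.
\end{proof}

In the even case the potential is unbounded below, and we must allow for solutions that run off to $-\infty$. We say that $V_\kappa$ \emph{escapes} if at some point
\[
V<0,\qquad V'\le0,\qquad V''<0,\qquad q<z .
\]
Then $V'''<0$ by \eqref{P}, so all four inequalities hold strictly from then on. Escape is therefore an open condition on $\kappa$, and an escaping solution stays negative. In the odd case we agree that no solution escapes.

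\begin{lem}\label{global}
Suppose $V=V_\kappa$ does not escape. Then it exists on $\R$, and in the even case it is bounded below. Moreover, either $\kappa$ is admissible or $E>0$ for large $z$.
\end{lem}

\begin{proof}
In the even case choose $z_-<0$ with $V>0$ on $(-\infty,z_-]$. Suppose $V$ first takes the value $-M$ at $\zeta$, where $pM^{p-1}>|z_-|$. Since $V$ does not escape, $V''(\zeta)\ge0$. Thus
\[
M^p+\zeta M\le a(\zeta)\le a(z_-)+M(\zeta-z_-),
\]
which bounds $M$ independently of $\zeta$. In both cases \eqref{aE} now gives $V^2\le C(1+|a|+|E|)$ on bounded intervals. Global existence follows from \eqref{drift} and Gronwall's inequality.

Suppose $E$ is never positive. Then $E<0$ and $V>0$ everywhere, so $a$ is decreasing. For $z\ge1$, \eqref{aE} gives
\[
\tfrac12V'^2+|E|\le\tfrac23zV^2+C/z .
\]
With $\beta=\frac32(\frac12-\alpha)\in(0,1)$ we obtain $|E|'\le-\beta z^{-1}(|E|-C/z)$. Hence $|E|=O(z^{-\beta})$, and $\int_z^\infty V^2=O(z^{-\beta})$ by \eqref{drift}. The displayed bound also gives $|(V^2)'|\le C\sqrt z\,V^2+Cz^{-3/2}$. Therefore
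\[
V(z)^2\le\int_z^{z+1}\big(V^2+|(V^2)'|\big)=O(z^{\frac12-\beta})=o(z^\alpha),
\]
and $\kappa$ is admissible.
\end{proof}

Next we show that a solution which is nearly at rest at the bottom of a deep well stays there. Put $\sigma_0=\frac{1+2\alpha}{3+2\alpha}\in(\frac13,\frac12)$ and fix $\sigma_1\in(\frac13,\sigma_0)$.

\begin{lem}\label{trap}
There is $Q$ with the following property. If a solution of \eqref{P} satisfies
\begin{equation}\label{T}
V>0,\qquad q>Q,\qquad -4<z/q<\sigma_1,\qquad |V'|+|V''|<3V
\end{equation}
at some point, then it is positive everywhere to the right of that point.
\end{lem}

\begin{proof}
At the given point the equation $v^p-zv=a$ has a root $v=V(1+O(1/Q))$. Continue this root in $z$, and set
\[
\hat q=pv^{p-1},\quad \sigma=z/\hat q,\quad \varepsilon=\hat q^{-3/2},\quad V=v(1+X),\quad V'=v\hat q^{1/2}Y .
\]
We work in the box $|X|,|Y|\le\eta$, $-5\le\sigma\le\sigma_0$, where the root is simple. Here $\eta$ is small and depends only on $p$.

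Let a dot denote $(\hat q-z)\,d/dz$, and put $\Theta=1-(1-\alpha)X/\alpha$. From \eqref{aE} and \eqref{drift},
\begin{gather*}
\dot v=\alpha\Theta v,\qquad \dot\varepsilon=-3\Theta\varepsilon,\qquad \dot\sigma=1-\sigma-2\Theta\sigma,\\
\dot X=\frac{1-\sigma}\varepsilon Y-\alpha\Theta(1+X),\qquad
\dot Y=-\frac{1-\sigma}\varepsilon\Pi_X-(1+\alpha)\Theta Y .
\end{gather*}
The function $\Pi(X,\sigma)$ is defined by $\Pi(0,\sigma)=0$ and
\[
\Pi_X=\frac{(1+X)^p-1}p-\sigma X=(1-\sigma)X+\frac{X^2}\alpha+O(X^3).
\]
The energy $\mathcal H=\frac12Y^2+\Pi$ satisfies $v^2\hat q\,\mathcal H=E+av+\frac z2v^2-F_0(v)$. The right side is stationary in $v$, so \eqref{drift} gives
\[
\dot{\mathcal H}=(1-\sigma)\big[(\tfrac12-\alpha)X^2-\alpha X\big]-(2+2\alpha)\Theta\mathcal H .
\]
Now put
\[
\Lambda=\mathcal H+\varepsilon\,\frac{(X-\alpha)Y}{1-\sigma}.
\]
The added term has derivative $Y^2-(X-\alpha)\Pi_X+O(\varepsilon)$. The terms linear in $X$ cancel, and we are left with
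\[
\dot\Lambda=\big[1-(1-\sigma)(\tfrac32+2\alpha)\big]X^2-\alpha Y^2+O(|X|^3+|Y|^3+\varepsilon).
\]
Since $(1-\sigma)(\frac32+\alpha)\ge1$ in the box, it follows that $\dot\Lambda\le-\alpha\Lambda+C\varepsilon$ for small $\eta$.

Initially $\Lambda$ and $\varepsilon$ are $O(1/Q)$, and $\varepsilon$ decreases. So $X^2+Y^2\le C/Q$ while the solution is in the box. Also $\dot\sigma=1-3\sigma+O(\eta)$ points inward at $\sigma=-5$ and at $\sigma=\sigma_0$. For large $Q$ the solution never leaves the box. Since $v$ increases, $V$ stays positive.
\end{proof}

We can now describe the two ends of the family $V_\kappa$.

\begin{lem}\label{large}
If $\kappa$ is large, then $V_\kappa>0$ on $\R$.
\end{lem}

\begin{proof}
Write $r=-z$ and $G=\frac12V''^2+\frac12(q+r)V'^2-\alpha VV'$. Where $V>0$,
\[
G'=\Big(\frac{qV'}{\alpha V}-\frac12-\alpha\Big)V'^2 .
\]
Lemma \ref{family} shows that $G<0$ near $-\infty$. As long as $G<0$, $V>0$ and $r>0$, we have
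\begin{equation}\label{rest}
0<V'<\frac{2\alpha V}{q+r},\qquad |V''|<\frac V{\sqrt r}.
\end{equation}
If also $q\le r/3$, these bounds give $G'<0$. Hence \eqref{rest} holds up to the first point $z=-r_1<0$ at which $q=r/3$.

Let $r_2=\max(r_1,2)$. For $r\ge r_2$, the relation $a=V''+V^p+rV$ gives
\[
(1-r^{-3/2})rV\le a\le2rV .
\]
By \eqref{drift}, $\partial_r\log(ar^{\alpha-1})\le2r^{-5/2}$. Since $ar^{\alpha-1}\to\kappa$ as $r\to\infty$, we get $V(-r_2)\ge C^{-1}\kappa r_2^{-\alpha}$. But $q\le r_2/3$ at that point, so $r_2^3\ge C^{-1}\kappa^{p-1}$. Thus $r_1\to\infty$ with $\kappa$. For large $\kappa$, \eqref{T} holds at $-r_1$, and Lemmas \ref{trap} and \ref{global} apply.
\end{proof}

\begin{lem}\label{small}
There is $Z$ such that $V_\kappa(Z)>0$ and $E(Z)>0$ for all small $\kappa$. In the even case, $V_\kappa$ escapes for all small $\kappa$. In the odd case, the number of zeros of $V_\kappa$ in $(Z,\infty)$ tends to infinity as $\kappa\to0$.
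\end{lem}

\begin{proof}
Consider the inequalities
\[
V>0,\qquad 4V'>\sqrt z\,V,\qquad 2V''>\sqrt z\,V' .
\]
For large $z$ they are preserved as long as $q\le z/2$. Indeed, then $V'''\ge zV'/2$, and each of $4V'-\sqrt zV$ and $2V''-\sqrt zV'$ would have positive derivative at a first point where it vanished.

By Laplace's method $\Psi_0^{(k+1)}/\Psi_0^{(k)}\sim\sqrt z$ as $z\to\infty$. Also $E/\kappa^2$ converges as $\kappa\to0$ to a primitive of $(\frac12-\alpha)\Psi_0^2$, which tends to $+\infty$. So we can fix a large $Z$ at which the three inequalities and $E>0$ hold for all small $\kappa$.

Let $c$ be the first point beyond $Z$ at which $q=z/2$. It exists because $V$ grows at least exponentially until then, and $c\to\infty$ as $\kappa\to0$. On $[Z,c]$ we have $(V/\sqrt z)'\ge V/8$. Hence $\kappa+\int_Z^cV\le CV(c)/\sqrt c$, and \eqref{drift} gives
\[
|a(c)|\le CV(c)/\sqrt c,\qquad 0<E(c)\le CV(c)^2/\sqrt c .
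\]
Put $b=c^{-3/2}$ and $\xi=\sqrt c\,(z-c)$, and rescale by $V=c^{\alpha/2}\phi$, $a=c^{1+\alpha/2}\tilde a$, $E=c^{1+\alpha}\tilde E$. Then
\begin{gather*}
\phi_{\xi\xi}=\tilde a+(1+b\xi)\phi-f_0(\phi),\qquad
\tfrac12\phi_\xi^2=\tilde E+\tilde a\phi+\tfrac12(1+b\xi)\phi^2-F_0(\phi),\\
\tilde a_\xi=-(1-\alpha)b\phi,\qquad \tilde E_\xi=(\tfrac12-\alpha)b\phi^2 .
\end{gather*}
At $\xi=0$ we have $\phi=(2p)^{-\alpha/2}>\frac12$, $\phi_\xi>0$, $\tilde a=O(b)$ and $0<\tilde E=O(b)$.

Consider $0\le\xi\le b^{-1/4}$, stopping in the even case when $\phi=-\frac12$. While $|\phi|\le2$ we have $\tilde a,\tilde E=O(b^{3/4})$. The energy identity then keeps $|\phi|<2$. Each excursion into $|\phi|>\frac12$ follows a homoclinic orbit of $\phi_{\xi\xi}=\phi-f_0(\phi)$ up to an error $o(1)$. So it returns transversally to $|\phi|=\frac12$ in bounded time.

After the first excursion $\tilde E\ge\theta b$ for a fixed $\theta>0$. Since $\tilde a^2=O(b^{3/2})$, from then on
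\[
\phi_\xi^2\ge\theta b+\tfrac12\phi^2\qquad\text{whenever }|\phi|\le\tfrac12 .
\]
Thus each time $\phi$ enters this strip, it crosses it monotonically in time $O(\log(1/b))$. In the odd case this gives at least $b^{-1/4}/(C\log(1/b))$ zeros. In the even case $\phi$ reaches $-\frac12$ with $\phi_\xi<0$ and $\phi_{\xi\xi}<0$, so $V_\kappa$ escapes.
\end{proof}

\begin{remark}
The usual two-sided shooting argument is not enough here. A solution on the border between the two behaviors could be a growing wave train with infinitely many crests. The next lemma prevents new crests from being created far to the right on a solution that later vanishes. This will let us exclude such a border by counting crests.
\end{remark}

\begin{lem}\label{birth}
Fix $Z\ge1$ and a bounded set of Cauchy data at $Z$. There is $Z_1>Z+1$ with the following property. Suppose that a solution of \eqref{P} with such data is positive on $[Z,\zeta]$, where $\zeta\ge Z_1$, and that
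\[
0\le V'(\zeta)\le V(\zeta),\qquad -V(\zeta)\le V''(\zeta)\le0 .
\]
Then \eqref{T} holds at $\zeta$.
\end{lem}

\begin{proof}
Define $h>0$ by $ph^{p-1}=3z$, and put $\mu=a-(h^p-zh)$. Then $\mu'=-(1-\alpha)(V-h)$. Convexity of $V^p$ gives $V''\le\mu-2z(V-h)$. With $\nu=(1-\alpha)/2$ these combine to
\[
(z^\nu\mu)'\ge\nu z^{\nu-1}V'' .
\]
Moreover
\[
\int_Z^\zeta z^{\nu-1}V''=\Big[z^{\nu-1}V'+(1-\nu)z^{\nu-2}V\Big]_Z^\zeta+(1-\nu)(2-\nu)\int_Z^\zeta z^{\nu-3}V\ge-C .
\]
So $\mu(\zeta)\ge-C$. Since $V''(\zeta)\le0$, at $\zeta$ we have
\[
V^p-\zeta V\ge a\ge h^p-\zeta h-C .
\]
Divide by $\zeta^{1+\alpha/2}$. The function $y^p-y$ is strictly convex for $y>0$, with its minimum where $py^{p-1}=1$. Hence, as $\zeta\to\infty$, either $q(\zeta)\ge(3-o(1))\zeta$ or $q(\zeta)\le(1-2\theta)\zeta$, where $\theta>0$ depends only on $p$. The first alternative gives \eqref{T}.

Suppose the second holds, and let $\omega(s)=V'(\zeta-s)$ for $0\le s\le1$. Then $\omega(0)\ge0$, $\omega_s(0)\ge0$ and $\omega_{ss}=(z-q)\omega+\alpha V$. As long as $\omega\ge0$ we have $V\le V(\zeta)$, and so $z-q\ge\theta\zeta$. Hence $\omega$ is nonnegative and increasing on $[0,1]$.

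Thus $V$ is concave and positive on $[\zeta-1,\zeta]$, which gives $V(\zeta-s)\ge V(\zeta)/2$ for $s\le\frac12$. By comparison,
\[
\omega(s)\ge\frac{\alpha V(\zeta)}{2\theta\zeta}\Big(\cosh\big(s\sqrt{\theta\zeta}\big)-1\Big),\qquad 0\le s\le\tfrac12 .
\]
For large $\zeta$ the integral of $\omega$ over $[0,\frac12]$ exceeds $V(\zeta)$. This contradicts positivity.
\end{proof}

Let $\mathcal B$ be the set of $\kappa>0$ for which $V_\kappa$ does not escape and has finitely many zeros.

\begin{prop}\label{open}
Suppose that no $\kappa$ is admissible, and let $\kappa_0\in\mathcal B$. Then there are a neighborhood $I$ of $\kappa_0$ and a number $Z$ such that, for $\kappa\in I$, the solution $V_\kappa$ neither escapes nor vanishes in $[Z,\infty)$.
\end{prop}

\begin{proof}
The function $V_{\kappa_0}$ eventually has one sign. In the even case the sign is positive, since otherwise $V_{\kappa_0}$ is bounded by Lemma \ref{global} and $\kappa_0$ is admissible. In the odd case we make the sign positive by replacing every $V_\kappa$ with $-V_\kappa$ if necessary.

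By Lemma \ref{global} we can choose $Z\ge1$ with $V_{\kappa_0}>0$ on $[Z,\infty)$ and $E(Z)>0$. Choose a compact interval $I\subset(0,\infty)$ around $\kappa_0$ on which $V_\kappa(Z)>0$ and $E(Z)>0$. For $\kappa\in I$ all zeros beyond $Z$ are simple. So the set $O$ of $\kappa\in I$ for which there is such a zero is relatively open. If $\kappa\in I\setminus O$, then $V_\kappa$ does not escape and is global. It remains to show that $O$ is empty.

Otherwise some component $J$ of $O$ has an endpoint $\kappa_*\notin O$. The first zero $\zeta(\kappa)$ beyond $Z$ is continuous on $J$ and tends to infinity as $\kappa\to\kappa_*$. Take $Z_1$ from Lemma \ref{birth}. For $\kappa\in J$, every critical point of $V_\kappa$ in $[Z_1,\zeta(\kappa))$ is nondegenerate. Indeed, at a degenerate one, Lemmas \ref{birth} and \ref{trap} would keep $V_\kappa$ positive forever.

Choose $Z_2\ge Z_1$ with $V_{\kappa_*}'(Z_2)\ne0$. For $\kappa\in J$ near $\kappa_*$, the derivative $V_\kappa'$ vanishes at neither end of $[Z_2,\zeta(\kappa)]$. So the number of critical points in this interval is constant. Passing to the limit, we see that $V_{\kappa_*}'$ changes sign only finitely often beyond $Z_2$.

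Thus $V=V_{\kappa_*}$ is eventually positive and monotone. Since $\kappa_*$ is not admissible, $V$ increases to infinity. We also have $\liminf_{z\to\infty}V'=0$. Otherwise $V$ grows at least linearly while $a$ decreases, and then $V''=a+zV-V^p\to-\infty$, which is impossible.

Choose $z_1\ge Z_1$ such that $0<V'(z_1)\le1$, and such that $V\ge1$ and $V'\ge0$ on $[z_1,\infty)$. For small $\delta\in(0,1)$, the function $V'+\delta z$ attains its minimum over $[z_1,\infty)$ at an interior point. There $0\le V'\le1$ and $V''=-\delta$, so \eqref{T} holds by Lemma \ref{birth}. This is an open condition. By Lemma \ref{trap}, no $\kappa$ near $\kappa_*$ belongs to $O$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profile}]
Suppose that no $\kappa$ is admissible. By Proposition \ref{open} the set $\mathcal B$ is open. By Lemma \ref{large} it has a component $(\kappa_1,\infty)$ with $\kappa_1\ge0$.

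If $\kappa_1>0$, then $V_{\kappa_1}$ does not escape, because escape is an open condition. Lemma \ref{global} then gives $Z$ with $V_{\kappa_1}(Z)\ne0$ and $E(Z)>0$. If $\kappa_1=0$, take $Z$ from Lemma \ref{small}. In both cases $V_\kappa(Z)\ne0$ and $E(Z)>0$ for $\kappa$ in some interval $(\kappa_1,\kappa_1+\delta)$.

For these $\kappa$ the zeros in $(Z,\infty)$ are simple, and by Proposition \ref{open} they lie in a bounded set locally uniformly in $\kappa$. Their number is therefore a constant $n$. If $\kappa_1>0$, then $V_{\kappa_1}$ has at most $n$ zeros beyond $Z$. This gives $\kappa_1\in\mathcal B$, a contradiction. If $\kappa_1=0$, we contradict Lemma \ref{small}.

So some $\kappa$ is admissible, and Lemma \ref{decay} completes the proof.
\end{proof}

\section{Polynomial Nonlinearities and the Linearized Equation}

Now let $f$ be a polynomial with leading term $f_0=u^p$, $p\ge6$. Let $u_0=\lambda^{-\alpha}V(z)$ with $V$ from Theorem \ref{profile}. This function is not square integrable, and it ignores the lower order terms of $f$. We first correct it until the error vanishes to infinite order at $t=0$. We then solve backward from the singular time. The backward compactness method goes back to Merle \cite{Merle}, and the use of high order vanishing to Bourgain and Wang \cite{BoW}. No information on the stability of $V$ is needed.

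\begin{notation}
Let $\Omega=\{(x,t):t\le0\}\setminus\{(0,0)\}$, $\rho=(x^6+t^2)^{1/6}$ and $D=x\partial_x+3t\partial_t$. We call $w$ homogeneous of degree $b$ if $Dw=bw$. Let $\cS^\beta$ be the space of $w\in C^\infty(\Omega)$ annihilated by some power of $D-\beta$. Its elements are the finite sums of terms $\rho^\beta(\log\rho)^k\Phi$, with $\Phi\in C^\infty(\Omega)$ homogeneous of degree zero.
\end{notation}

By \eqref{symbol}, $|\partial_x^ku_0|\le C_k\rho^{-\alpha-k}$. The equation then bounds all time derivatives away from the origin. So $u_0$ extends smoothly to $\Omega$ and belongs to $\cS^{-\alpha}$. The linearized operator is
\[
\cM w=w_t+w_{xxx}+(pu_0^{p-1}w)_x .
\]

\begin{prop}\label{solve}
For every real $\beta$, the map $\cM:\cS^\beta\to\cS^{\beta-3}$ is onto.
\end{prop}

\begin{proof}
Fix $\Phi$ of degree zero. For $b\in\mathbb C$ we seek a homogeneous solution $w_b=\lambda^bW(z)$ of $\cM w_b=\rho^{b-3}\Phi$. We have
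\[
\cM(\lambda^bW)=-\lambda^{b-3}\big[W'''+((q-z)W)'+(b+1)W\big].
\]
So the homogeneous solutions on $t<0$ form a three-dimensional affine space.

Consider those that extend smoothly to $t=0$, $x>0$. The boundary value is $dx^b$ for a constant $d$. The equation then determines the whole Taylor series in $t$, with coefficients holomorphic in $b$ and affine in $d$. Borel's lemma realizes this series by a function $x^bg(t/x^3)$, locally holomorphically in $b$ and affinely in $d$.

A homogeneous function is flat on this half-line exactly when its profile is rapidly decreasing at $z=-\infty$. By Lemma \ref{ends}, each $d$ therefore gives exactly one solution, and these solutions form an affine line. In the same way, the solutions that extend smoothly to $t=0$, $x<0$ form an affine plane. Both have local holomorphic parametrizations.

The line and the plane meet in exactly one point, unless $\cM w=0$ has a nonzero solution in $C^\infty(\Omega)$ of degree $b$. These exceptional $b$ are locally the zeros of a holomorphic determinant. So they form either a discrete set or all of $\mathbb C$.

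If a real $b<-\frac12$ is exceptional, then $w(t)\in H^\infty(\R)$ and $\|w(t)\|_{L^2}^2$ is a positive multiple of $|t|^{(2b+1)/3}$. On the other hand,
\[
\Big|\frac d{dt}\|w\|_{L^2}^2\Big|\le\|(pu_0^{p-1})_x\|_{L^\infty}\|w\|_{L^2}^2\le\frac C{|t|}\|w\|_{L^2}^2 .
\]
Hence very negative $b$ are not exceptional, and the exceptional set is discrete.

By Cramer's rule, $w_b$ is meromorphic near $b=\beta$, with values in $C^\infty(\Omega)$. Write $w_b=\sum_{k\ge-m}(b-\beta)^kw^{[k]}$. The identity $Dw_b=bw_b$ gives $(D-\beta)w^{[k]}=w^{[k-1]}$, so $w^{[k]}\in\cS^\beta$. Finally $\cM w^{[k]}=\rho^{\beta-3}(\log\rho)^k\Phi/k!$ for $k\ge0$, and such functions span $\cS^{\beta-3}$. For a real right side we take real parts.
\end{proof}

We call $\mathcal R(u)=u_t+u_{xxx}+(f(u))_x$ the residual of $u$. Fix a smooth cutoff $\chi$, supported in $[-1,1]$ and equal to one near zero.

\begin{lem}\label{formal}
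There is $\tilde u\in C^\infty(\Omega)$ whose residual extends smoothly to the origin and is flat there. For $\rho\le2$ it satisfies
\[
|\partial_x^k\partial_t^j(\tilde u-u_0)|\le C_{jk}\,\rho^{-\alpha/2-k-3j}.
\]
\end{lem}

\begin{proof}
Insert a formal series $\sum_{n\ge0}u_n$, with $u_n\in\cS^{(n-1)\alpha}$, into \eqref{gkdv}. Since $(p-1)\alpha=2$, the term $(u_{n_1}\cdots u_{n_j})_x$ belongs to $\cS^{(n-1)\alpha-3}$ with
\[
n=n_1+\dots+n_j+p-j .
\]
The equation at level $n=0$ holds by the choice of $u_0$. At level $n\ge1$ it prescribes $\cM u_n$ in terms of $u_0,\dots,u_{n-1}$, and Proposition \ref{solve} provides $u_n$.

Put $\tilde u=u_0+\sum_{n\ge1}\chi(\rho/\delta_n)u_n$. As in Borel's lemma, if $\delta_n\to0$ fast enough then $\tilde u$ is asymptotic to $\sum u_n$ at the origin, with all derivatives. So every derivative of $\mathcal R(\tilde u)$ is $O(\rho^N)$ for every $N$. The stated bound holds because every $u_n$ with $n\ge1$ has nonnegative degree.
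\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For small $\delta>0$ put
\[
u_*=\bar u+\chi(x/\delta)(\tilde u-\bar u).
\]
This is well defined on the line and on the torus. Its residual is smooth up to $t=0$, supported in $|x|\le\delta$, and flat at the origin.

Next solve
\[
g_t=-\mathcal R(u_*)-g_{xxx}-\big(f(u_*+g)-f(u_*)\big)_x
\]
as a formal series $g=\sum_{j\ge1}g_j(x)t^j$. Each term of the recursion contains a derivative of $\mathcal R(u_*)$ or of an earlier $g_j$. Its other factors grow at most like a power of $1/|x|$. So each $g_j$ is smooth, supported in $|x|\le\delta$, and flat at $x=0$.

Borel's lemma gives a smooth $g$ with this series and this support. It is flat at the origin. Hence the residual of $u_a=u_*+g$ is smooth up to $t=0$ and flat at every point of that line. For small $|t|$ and all $k,m,M$,
\begin{equation}\label{approx}
|\partial_x^ku_a|\le C_k\lambda^{-\alpha-k},\qquad \|\mathcal R(u_a)(t)\|_{H^m}\le C_{m,M}|t|^M .
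\end{equation}

Let $t_n\uparrow0$, and let $u_a+w_n$ solve \eqref{gkdv} backward in time with $w_n(t_n)=0$. The standard energy method \cite{Kato} gives a unique solution with $w_n(t)\in H^\infty$, which continues as long as $\|w_n\|_{H^2}$ is bounded. For $m\ge2$ put
\[
\mathcal N_m^2=\sum_{k=0}^m\lambda^{2k}\|\partial_x^kw_n\|_{L^2}^2 .
\]
We claim that, while $\|w_n\|_{H^2}\le1$,
\begin{equation}\label{energy}
\Big|\frac{d\mathcal N_m}{dt}\Big|\le\frac{K_m}{|t|}\,\mathcal N_m+C_{m,M}|t|^M ,
\end{equation}
with $K_m$ independent of $n$ and $M$.

To see this, at a fixed time put $y=x/\lambda$, $U=\lambda^\alpha u_a$, $W=\lambda^\alpha w_n$ and $f_\lambda(v)=\lambda^{p\alpha}f(\lambda^{-\alpha}v)$. The polynomial $f_\lambda$ has bounded coefficients. All $y$-derivatives of $U$ are bounded by \eqref{approx}, and $W$ and $W_y$ are bounded. One integration by parts in the top order term, together with the Gagliardo--Nirenberg inequalities, gives the usual estimate
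\[
\big|\langle\partial_y(f_\lambda(U+W)-f_\lambda(U)),W\rangle_{H^m_y}\big|\le C_m\|W\|_{H^m_y}^2 .
\]
In the original variables this contributes at most $C_m\lambda^{-3}\mathcal N_m^2$ to the derivative of $\mathcal N_m^2$. So does differentiating the weights. The term $\partial_x^3w_n$ contributes nothing. Since $\lambda^3=3|t|$, this proves \eqref{energy}.

For $M>K_m$, Gronwall's inequality gives
\[
\mathcal N_m(t)\le C_{m,M}\int_t^{t_n}\Big(\frac t\tau\Big)^{K_m}|\tau|^M\,d\tau\le C_{m,M}|t|^{M+1}.
\]
The case $m=2$ shows that $\|w_n\|_{H^2}\le\frac12$ on $[-t_0,t_n]$, for some $t_0>0$ independent of $n$. So $w_n$ exists there and all the estimates hold. The equation bounds $\partial_tw_n$ as well. A subsequence therefore converges locally, with all derivatives, to a function $w$. Then $u=u_a+w$ solves \eqref{gkdv} on $[-t_0,0)$, and $\|w(t)\|_{H^m}=O(|t|^M)$ for all $m$ and $M$.

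The two limits in the theorem now follow from \eqref{symbol} and Lemma \ref{formal}. In particular, every contribution to $u_x-\bar u_x$ other than $\chi(x/\delta)\partial_xu_0$ has $L^2$ norm $O(\lambda^{-(1+\alpha)/2})$.

It remains to check smallness. We have $|\partial_x^k(u_*-\bar u)|\le C|x|^{-\alpha-k}$ for $k=0,1$, with $C$ independent of $\delta$ and $t$. Split $u_*-\bar u$ into smooth dyadic pieces supported where $|x|\sim\ell\lesssim\delta$. By interpolation each piece has $H^s$ norm at most $C\ell^{s_c-s}$. Hence $\|u_*-\bar u\|_{H^s}\le C\delta^{s_c-s}$. Also $g(t)$ and $w(t)$ tend to zero in $H^1$. We choose first $\delta$ and then $t_0$ small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
Theorem \ref{main} with $\bar u=0$ covers focusing $f$ of degree at least six. The other cases are classical \cite{Kato}, and we recall why they hold on both domains. Normalize $f(0)=F(0)=0$. The conserved quantities $\int u^2$ and $\int(\frac12u_x^2-F(u))$ bound the $H^1$ norm. For $p\le4$ this follows from the Gagliardo--Nirenberg inequality, and for nonfocusing $f$ from $F(u)\le Cu^2$. Then
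\[
\frac d{dt}\int\Big(u_{xx}^2-\frac53f'(u)u_x^2\Big)=\int\Big(\frac1{12}f''''(u)u_x^5+\frac53f'(u)f''(u)u_x^3\Big),
\]
and the right side is $O(1+\|u_{xx}\|_{L^2}^{3/2})$. So the $H^2$ norm stays finite.
\end{proof}

\section{Examples}

\subsection{Periodic Waves of the Sextic Equation (KdV-5)}

For $f=u^6$ we have $\alpha=2/5$ and $s_c=1/10$. The solutions of Theorem \ref{main} have amplitude of order $|t|^{-2/15}$, and $\|u_x-\bar u_x\|_{L^2}$ is of order $|t|^{-3/10}$.

Let $\bar u$ be a periodic traveling wave, and let $\X$ be a torus holding any number of its periods. When the index of \cite{BJK} vanishes, the wave is orbitally stable in the energy norm, so data close to it in $H^1$ give global solutions. Theorem \ref{main} shows that every $L^2$ neighborhood of the same wave nevertheless contains smooth data that blow up. Taking $\X=\R$ gives blow-up from localized perturbations.

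\subsection{Example: Real Powers}

\begin{thm}\label{real}
Let $p>5$ be real, and let $f=|u|^{p-1}u$ or $f=|u|^p$. Then \eqref{gkdv} has a solution in $C([-t_0,0);H^2(\R))$ such that $\lambda^{\alpha+1/2}\|u_x\|_{L^2}$ has a finite positive limit as $t\uparrow0$.
\end{thm}

\begin{proof}
Take $V=V_\kappa$ with $\kappa$ admissible. Now $u_0$ is an exact solution, but we must cut it off without using high derivatives of $f$ at zero. Let $\vartheta>0$ be smooth, equal to $1$ on $[-1,1]$ and to $e^{-|x|}$ for $|x|\ge2$. The residual of $\vartheta u_0$ is supported in $|x|\ge1$.

Consider a half-line on which $u_0(x,0)\ne0$, and put $\omega=\vartheta|x|^{-\alpha}$. For $|x|\ge\frac12$ and small $|t|$, Lemmas \ref{family} and \ref{decay} show that $\vartheta u_0$ is smooth up to $t=0$. Its modulus is comparable to $\omega$, and all its derivatives are $O(\omega)$. Also $f^{(i)}(v)=O(\omega^{p-i})$ whenever $|v|$ is comparable to $\omega$.

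The recursion in the proof of Theorem \ref{main} therefore produces coefficients $g_j$ that vanish for $|x|\le1$ and are $O(\omega)$ with all derivatives. By Taylor's formula,
\[
u_a=\vartheta u_0+\sum_{j=1}^Mg_jt^j
\]
has residual $O(|t|^M)$ in $H^2$ on this half-line. If $\kappa_+=0$, take $g_j=0$ for $x<0$. The last assertion of Lemma \ref{decay} gives the same bound there.

Since $f\in C^5$, the local theory in $H^2$ applies, and so does \eqref{energy} with $m=2$. For $|t|$ small depending on $M$, the constant $K_2$ can be taken independent of $M$. Fix $M>K_2+1$ and pass to the limit as before.
\end{proof}

\subsection{Example: The Critical Power (KdV-4)}

For $p=5$ we have $\alpha=\frac12$, and \eqref{drift} makes $E$ constant. On $V_\kappa$ its value is $-\kappa^2/2$, so no member of the family ever reaches zero. A tail $\kappa_+z^{-1/2}$ satisfying \eqref{symbol} at $+\infty$ would give $E=\kappa_+^2/2\ge0$. Hence no $V_\kappa$ is a profile. This agrees with the fact that the critical blow-up of \cite{MM} is not self-similar, and it explains why degree five is absent from Corollary \ref{class}.

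\section{Conclusions}

We have constructed a self-similar profile for every supercritical power. From it we obtained finite time blow-up, on the line and on the torus, for every focusing polynomial of degree at least six. The mechanism is the sign of the drift of $E$ in \eqref{drift}, combined with a count of zeros and crests.

The method has limits. It does not show that the profile is unique, positive or stable, so it gives no open set of blow-up data of the kind found in \cite{Lan} near $p=5$. Our perturbations of a traveling wave are small only below the critical regularity. In particular, we have not proved that the unstable eigenvalues counted in \cite{BJK} themselves lead to blow-up.

The computations in \cite{BDKM} suggest that a profile with a single crest attracts one branch of the unstable manifold of the solitary wave. If so, the same should hold for long periodic waves close to it. A first step would be an index theorem for the operator $\cM$. In the variable $z$ it has the Hamiltonian form $\partial_z\mathcal L$, up to a shift of the spectral parameter, with $\mathcal L=-\partial_z^2+z-f_0'(V)$.

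\end{document}
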